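\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}

\title[Hessian of Hausdorff dimension at cusps]{Hessian of Hausdorff dimension at cusps, and limit sets thinner than the Apollonian gasket}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\QC}{\mathcal{QC}}
\newcommand{\EE}{\mathbf E}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\fp}{\mathrm{f.p.}\!}
\DeclareMathOperator{\Hff}{Hff}
\DeclareMathOperator{\PSL}{\mathsf{PSL}}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\setlist[enumerate,1]{label={\upshape(\roman*)}}
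\numberwithin{equation}{section}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}{Corollary}
\renewcommand{\thecorA}{\Alph{corA}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{obs}[thm]{Remark}

\begin{document}

\begin{abstract}
We show that there is a convex cocompact acylindrical hyperbolic $3$-manifold whose limit set has smaller Hausdorff dimension than the Apollonian gasket. This disproves a conjecture of Douba--Sambarino--Vargas Pallete. We deduce it from a converse to Bowen's theorem: a geometrically finite Kleinian group with connected limit set and a rank one cusp locally minimizes Hausdorff dimension on all of its finite covers only if its limit set is a round circle. The main tool is a formula identifying the Hessian of Hausdorff dimension on large covers with the Hessian of a M\"obius energy of the limit set.
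\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Hausdorff dimension of the limit set defines a natural function on every deformation space of Kleinian groups, and a basic problem is to locate its minima. Let $\G<\PSL_2(\C)$ be a non-elementary geometrically finite group, with limit set $\Lambda$ and non-empty domain of discontinuity $\Omega$. Its quasiconformal deformations form a finite dimensional complex manifold $\QC(\G)$, and we denote by
$$\Hff:\QC(\G)\to\R$$
the dimension of the limit set. For closed surface groups the minima, and the behaviour of $\Hff$ around them, are completely understood.

\begin{thm}[Bowen \cite{Bow}, Bridgeman--Taylor \cite{BT}, McMullen \cite{McM08}]\label{t.classical}
If $\G$ is a cocompact Fuchsian group, then $\Hff$ attains its minimum $1$ exactly on the Fuchsian locus. Along this locus, the Hessian of $\Hff$ on purely imaginary directions is a positive multiple of the Weil--Petersson metric.
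\end{thm}

Bridgeman \cite{Bri} proved that at any critical point in quasi-Fuchsian space the Hessian is positive on a subspace of at least half the dimension. Bridgeman--Pozzetti--Sambarino--Wienhard \cite{BPSW} extended the Hessian formula to hyperconvex representations. They also found a half-dimensional non-negative subspace at the critical points of every convex cocompact Kleinian group. These results obstruct local maxima, but they do not decide whether a given critical point is a minimum.

Beyond surface groups, the main case of the problem is that of acylindrical manifolds. Their convex cocompact structures have Sierpi\'nski carpets as limit sets, and for each such manifold the dimension stays away from $1$, by Canary--Minsky--Taylor \cite{CMT}. The natural candidate for the infimum over all of them is the dimension of the Apollonian gasket $\mathcal A$,
$$\delta_{\mathcal A}=\dim\mathcal A=1.30568\ldots$$
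(see McMullen \cite{McM98}). The gasket is the limit set of a geometrically finite acylindrical manifold with rank one cusps, and it is a limit of carpets whose dimensions tend to $\delta_{\mathcal A}$. By symmetry, it is also a critical point of $\Hff$ on every finite cover. Douba--Sambarino--Vargas Pallete \cite[Conjecture 5.1]{DSV} conjectured that $\delta_{\mathcal A}$ is the infimum of the dimension over all convex cocompact acylindrical hyperbolic $3$-manifolds, and that among geometrically finite ones it is attained precisely by the Apollonian manifolds. Our first result shows that this is false.

\begin{thmA}\label{tA}
There is a convex cocompact acylindrical hyperbolic $3$-manifold whose limit set has Hausdorff dimension strictly smaller than $\delta_{\mathcal A}$.
\end{thmA}

The reason has nothing to do with the particular shape of the gasket. The second main result says that a rank one cusp always makes the dimension unstable, as soon as it exceeds $1$.

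\begin{thmA}\label{tB}
Let $\G$ be a torsion-free geometrically finite Kleinian group with a rank one cusp and $\dim\Lambda>1$. Then some finite index subgroup $\G'<\G$ is not a local minimum of $\Hff:\QC(\G')\to\R$.

More precisely, if $\G$ is a critical point of $\Hff$, there are $c>0$ and subgroups $\G_n<\G$, of finite index tending to infinity, such that $\G_n$ is a critical point in $\QC(\G_n)$ and the Hessian there is negative definite on a subspace of dimension at least $c\,[\G:\G_n]$.
\end{thmA}

The dimension of $\QC(\G_n)$ is at most a constant times $[\G:\G_n]$, so a definite proportion of all directions is negative. A connected limit set of a finitely generated Kleinian group is a round circle or has dimension larger than $1$ (Bishop--Jones \cite{BJ}). We thus obtain a converse to the minimality in Theorem \ref{t.classical}.

\begin{corA}\label{cA}
Let $\G$ be a geometrically finite Kleinian group with connected limit set and a rank one cusp. Every finite index subgroup of $\G$ is a local minimum of $\Hff$ on its deformation space if and only if $\Lambda$ is a round circle.
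\end{corA}

In particular no manifold with a rank one cusp, Apollonian or not, minimizes the dimension among geometrically finite acylindrical manifolds.

Theorem \ref{tB} relies on a formula for the Hessian that does not require cusps. Let $\delta=\dim\Lambda$ and let $\nu$ be the Patterson--Sullivan measure. If $f$ is a homeomorphism of the sphere that is conformal near $\Lambda$, define its \emph{M\"obius energy} by
$$\EE(f)=\iint_{\Lambda\times\Lambda}\left(\frac{|f'(x)f'(y)|^\delta}{|f(x)-f(y)|^{2\delta}}-\frac1{|x-y|^{2\delta}}\right)d\nu(x)\,d\nu(y).$$
When $\Lambda$ is a circle and $\delta=1$ this is, up to normalization, the knot energy of O'Hara \cite{OH} and Freedman--He--Wang \cite{FHW} of the curve $f(\Lambda)$.

Let $\mu$ be a smooth Beltrami differential with compact support in $\Omega$; it is not invariant under $\G$. Let $f_t$ be a quasiconformal map with dilatation $t\mu$, and write $\EE_\mu(t)=\EE(f_t)$. For a finite index subgroup $\G_n<\G$, let $\delta_n(t)$ be the value of $\Hff$ at the deformation of $\G_n$ with dilatation $t\sum_{\g\in\G_n}\g^*\mu$.

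\begin{thmA}\label{tC}
Let $\G$ be a torsion-free geometrically finite Kleinian group with $1<\delta<2$. There are a constant $C_\G>0$ and a sequence $(\G_n)$ of finite index normal subgroups such that, for every $\mu$ as above,
$$[\G:\G_n]\,\delta_n'(0)=C_\G\,\EE_\mu'(0)\qquad\text{and}\qquad\lim_{n\to\infty}\,[\G:\G_n]\,\delta_n''(0)=C_\G\,\EE_\mu''(0).$$
The first equality holds for every finite index subgroup.
\end{thmA}

At a rank one cusp and at large scales, the limit set looks like a straight line and $\nu$ like Lebesgue measure, while the exponent remains $\delta$. For $\delta=1$, reparametrizing the line does not change the energy; these are the Fuchsian directions in Theorem \ref{t.classical}. For $1<\delta<3/2$ the same directions become strictly negative, because
$$1-\delta^2(3-2\delta)=(\delta-1)^2(2\delta+1)>0.$$
For $\delta\geq3/2$ a suitable complex multiple of them is negative. Geometrically, one lowers the dimension of the gasket by letting the width of the strip between two tangent discs oscillate slowly.

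\begin{obs}
The proof gives no numerical bound on the gap in Theorem \ref{tA}, and the value of the infimum remains unknown. It does not produce packings by round discs, so it says nothing about minimality of $\delta_{\mathcal A}$ among those.
\end{obs}

\subsection*{Outline of the paper}
Section \ref{s.2} collects the background: the spectral description of $\delta$, expanding covers, and the realization of a quasiconformal deformation by a family of metrics on $\HH^3$. In Section \ref{s.3} we express the derivatives of the M\"obius energy as integrals over $\HH^3$. In Section \ref{s.4} we find negative directions for the energy at a cusp. Section \ref{s.5} contains the proofs of Theorems \ref{tC}, \ref{tB} and \ref{tA}, in this order.

\section{Kleinian groups}\label{s.2}

Until Section \ref{s.proofA}, $\G$ is torsion-free and geometrically finite with $1<\delta<2$, and $M=\G\backslash\HH^3$. We write $a\lesssim b$ if $a\leq Cb$ for a constant $C$. Integrals over hyperbolic manifolds are taken with respect to volume.

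\subsection{Basic notions}
We use the ball model, with metric $g$ and origin $o$, and set $h(p)=1-|p|$. Distances and derivatives on the sphere $S^2$ are chordal unless we choose an affine coordinate. The Poisson kernel is $P(p,x)=(1-|p|^2)/|p-x|^2$, and the visual measure from $p$ is $\omega_p=P(p,\cdot)^2\omega_o$. Let
$$\lambda=\delta(2-\delta)<1,\qquad P_x=P(\cdot,x)^\delta,\qquad u=\int P_x\,d\nu(x).$$
With $\Delta=-\dive\nabla$ one has $\Delta P_x=\lambda P_x$ and $|dP_x|=\delta P_x$. Hence $\Delta u=\lambda u$ and $|du|\leq\delta u$.

\begin{thm}[Sullivan \cite{Sul84,Sul87}, Lax--Phillips \cite{LP}]\label{t.spec}
The measure $\nu$ has no atoms, and $u$ descends to a function in $L^2(M)$. The number $\lambda$ is the bottom of the spectrum of $M$, and is a simple isolated eigenvalue. For geometrically finite groups with $\delta\leq1$ the bottom of the spectrum is $1$.
\end{thm}

On $\HH^3$ and on its quotients we consider the quadratic form
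$$\QQ(\varphi)=\int|d\varphi|^2-\lambda\varphi^2,$$
and denote its polarization by $\QQ(\cdot,\cdot)$. The spectrum of $\HH^3$ is $[1,\infty)$, so $\QQ$ is coercive on the Sobolev space $H^1(\HH^3)$.

\begin{lemma}\label{l.finite}
Let $D\subset\Omega$ be compact and $\sigma(p)=\omega_p(D)$. Then
$$\int_{\HH^3}\sigma u^2<\infty\qquad\text{and}\qquad\iint|x-y|^{2-2\delta}\,d\nu(x)\,d\nu(y)<\infty.$$
\end{lemma}

\begin{proof}
The $\G$-translates of $D$ have bounded multiplicity, so $\sum_{\g\in\G}\sigma\circ\g$ is bounded. Unfolding gives $\int_{\HH^3}\sigma u^2\lesssim\|u\|_{L^2(M)}^2$.

Now take for $D$ a disc, so that $\sigma\gtrsim h^2$. For $x\neq y$, consider the hyperbolic unit ball about the point of the geodesic $(x,y)$ nearest to $o$. There $h$ is comparable to $|x-y|$, and $P_xP_y$ to $|x-y|^{-2\delta}$. Thus $\int\sigma P_xP_y\gtrsim|x-y|^{2-2\delta}$, and we integrate against $\nu\otimes\nu$.
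\end{proof}

\subsection{Expanding covers}
We need covers that converge to $\HH^3$ and have a uniform spectral gap. The passage from expanders to such a gap goes back to Brooks \cite{Bro}, and to Bourgain--Gamburd--Sarnak \cite{BGS} in infinite volume.

\begin{prop}\label{p.covers}
There are finite index normal subgroups $\G_n<\G$ and $\eps>0$ such that, with $M_n=\G_n\backslash\HH^3$:
\begin{enumerate}
\item each non-trivial element of $\G$ lies in only finitely many $\G_n$;
\item $\QQ(\varphi)\geq\eps\|\varphi\|^2_{H^1}$ for all $\varphi\in H^1(M_n)$ that are $L^2$-orthogonal to $u$.
\end{enumerate}
\end{prop}

\begin{proof}
By Long--Lubotzky--Reid \cite{LLR} there are subgroups satisfying (i) for which the Cayley graphs of $\G/\G_n$ are expanders. One can also see this as follows. By Marden's stability theorem \cite{Mar}, $\G$ is isomorphic to a non-elementary Kleinian group with algebraic entries. Restricting scalars in the adjoint representation embeds it in some $\mathsf{GL}_d(\Z[1/q])$ with semisimple Zariski closure. By Salehi Golsefidy--Varj\'u \cite{SGV}, the kernels of the reductions modulo large primes then give expanders.

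For (ii) it suffices to prove the inequality with the $L^2$-norm. It holds for functions pulled back from $M$, by Theorem \ref{t.spec}, and these split off orthogonally. So if (ii) fails there are, along some sequence of covers, $\G$-equivariant maps $F_n$ from $\HH^3$ to the mean zero functions in $\ell^2(\G/\G_n)$ with $\int_M|F_n|^2=1$ and
$$\int_M|dF_n|^2-\lambda|F_n|^2=\int_Mu^2\,|d(F_n/u)|^2\longrightarrow0.$$
Then $\QQ(|F_n|)\to0$, so $|F_n|\to u/\|u\|$ in $L^2(M)$. Fix a ball in $\HH^3$ containing a unit ball and its images under the generators of $\G$. By the Poincar\'e inequality, $F_n/u$ is $o(1)$-close in $L^2$ on this ball to a constant vector. The norm of this vector is bounded below, and equivariance makes it almost invariant under the generators. This contradicts expansion.
\end{proof}

\subsection{Deformations as families of metrics}
We recall the visual extension of Thurston and Reimann \cite{Rei}; see also \cite[Appendix B]{McM96}. Averaging a continuous vector field $v$ on $S^2$ against the visual measures gives a smooth vector field $\ex v$ on $\HH^3$. The operator $\ex$ is linear and commutes with isometries, and it extends M\"obius fields to Killing fields. The field $\ex v$ is divergence free, and its strain is a visual average of $\bar\partial v$:
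$$\mathcal L_{\ex v}\,g\,(q)=\Re\int k(q,w)\,\bar\partial v(w)\,dA(w),$$
where the kernel $k$ is smooth and $|k(q,\cdot)|\,dA\lesssim\omega_q$.

Let $\mu$ be a Beltrami differential with $\|\mu\|_\infty\leq1$. For $|t|<1$ let $f_t$ be a smooth path of quasiconformal maps with dilatation $t\mu$ and $f_0=\mathrm{id}$, and put $v_t=\dot f_t\circ f_t^{-1}$. The time-dependent field $\ex v_t$ integrates to volume preserving bi-Lipschitz diffeomorphisms $\Phi_t$ of $\HH^3$ that extend $f_t$. We set
$$g_t=\Phi_t^*g.$$
This hyperbolic metric does not depend on the normalization of $f_t$, and it has the same volume form as $g$. It is natural in $\mu$. In particular, if $\mu$ is invariant under a Kleinian group $\G'$, then $g_t$ is too, and $\G'\backslash(\HH^3,g_t)$ is isometric to the quotient of $\HH^3$ by $f_t\G'f_t^{-1}$. If $\mu_j\to\mu$ in measure, the normalized maps $f_t$ and their $t$-derivatives converge uniformly, so the metrics converge on compact sets.

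We regard $g_t^{-1}$ as a bilinear form on covectors.

\begin{prop}\label{p.metrics}
There is a universal $t_0>0$ such that, for $|t|\leq t_0$, the form $g_t^{-1}(p)$ is smooth in $t$, with each derivative bounded independently of $p$ and $\mu$. Write
$$g_t^{-1}=g^{-1}+tA+t^2B+O(t^3).$$
\begin{enumerate}
\item $A(p)$ is linear in $\mu$, and $|A(p)|\lesssim\|\mu\|_{L^1(\omega_p)}$.
\item $B(p)$ is a bounded quadratic form in $\mu$, and $|B(p)|\lesssim\|\mu\|^2_{L^2(\omega_p)}$.
\item If $\mu$ is smooth with support $D$, then $|\partial_tg_t^{-1}(p)|+|\partial_t^2g_t^{-1}(p)|\leq C_\mu\,\omega_p(D)$ for $|t|\leq t_0$.
\end{enumerate}
\end{prop}

\begin{proof}
By naturality we may take $p=o$. Normalize $f_t$ to fix three equidistant points. By Ahlfors--Bers \cite{AB}, for complex $t$ with $|t|\leq2t_0$ the map $f_t$ is uniformly close to the identity. In charts it depends holomorphically on $t$ in $C^0\cap W^{1,2}$, with bounds independent of $\mu$.

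Changing variables by $f_t$ expresses $\ex v_t(q)$ as the integral of $\dot f_t$ times the Jacobian of $f_t$ times a smooth function of $(q,f_t)$. It is therefore smooth in $(t,q)$ near $q=o$, with uniform bounds, and so are $\Phi_t(o)$ and $D\Phi_t(o)$. The same change of variables gives
\begin{equation}\label{e.gdot}
\partial_tg_t=\Phi_t^*\,\Re\int k\big(\cdot,f_t(z)\big)\,\big(\partial f_t(z)\big)^2\,\mu(z)\,dA(z).
\end{equation}
This proves smoothness, and (i).

For (ii), change the normalization so that $v=\dot f_0$ is orthogonal to the M\"obius fields. Then $\|v\|_{W^{1,2}}\lesssim\|\mu\|_{L^2}$. Every term in the derivative of \eqref{e.gdot} at $t=0$ is a bounded bilinear expression in $v\in W^{1,2}$ and $\mu\in L^2$.

For (iii), equation \eqref{e.gdot} and Cauchy's estimates bound both derivatives by a constant times $\sup_{|\tau|\leq2t_0}\int_D|\partial f_\tau|^2$. When $\mu$ is smooth, the maps $f_\tau$ are uniformly bi-Lipschitz, so they distort cross-ratios by bounded factors. This property survives moving $p$ to $o$ and renormalizing. A map with this property that fixes three equidistant points is uniformly bi-Lipschitz. Hence the integral is at most $C_\mu\,\omega_p(D)$.
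\end{proof}

The same argument applies to finite dimensional linear families of Beltrami differentials. By Theorem \ref{t.spec} and the perturbation theory of a simple isolated eigenvalue, $\Hff$ is thus smooth near $\G$ in $\QC(\G)$.

\section{M\"obius energy}\label{s.3}

In this section $\mu$ is smooth, with compact support $D\subset\Omega$ and $\|\mu\|_\infty\leq1$. We keep the notation $f_t$, $\Phi_t$, $g_t$, $A$, $B$, and we put $\sigma(p)=\omega_p(D)$.

\subsection{Derivatives of the energy}
The measure $dm=|x-y|^{-2\delta}d\nu(x)d\nu(y)$ has the same form in every affine coordinate, provided $\nu$ is transformed as a conformal density. One has
$$\EE(f)=\iint\big(|R_f|^\delta-1\big)\,dm,\qquad R_f(x,y)=\frac{f'(x)f'(y)(x-y)^2}{(f(x)-f(y))^2}.$$
The function $R_f$ does not depend on the coordinate. It is holomorphic near $\Lambda\times\Lambda$, and $R_f-1$ vanishes to second order on the diagonal. By Lemma \ref{l.finite}, $\EE_\mu(t)$ is finite and can be differentiated under the integral sign.

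For a holomorphic vector field $v$ put $[v](x,y)=(v(x)-v(y))/(x-y)$ and
$$G_v=v'(x)+v'(y)-2[v],\qquad N_v=[v]^2-\tfrac12\big(v'(x)^2+v'(y)^2\big).$$
If $f_t(z)=z+tv(z)+t^2v_2(z)+O(t^3)$, then $\log R_{f_t}=tG_v+t^2(G_{v_2}+N_v)+O(t^3)$. Hence $\EE_\mu'(0)=\delta\Re\iint G_v\,dm$.

Assume that $\EE'_\mu(0)=0$ for every $\mu$. The field $v_2$ is smooth and $\bar\partial v_2$ is supported in $D$, so the term $G_{v_2}$ does not contribute. We get, for every $\theta\in\R$,
\begin{equation}\label{e.hess}
\EE_{e^{i\theta}\mu}''(0)=2\delta\left(\frac\delta4\iint|G_v|^2\,dm+\Re\Big(e^{2i\theta}\iint\Big(\frac\delta4G_v^2+N_v\Big)dm\Big)\right).
\end{equation}

\subsection{The energy as an integral on hyperbolic space}
For distinct $x,y\notin D$ define
$$P_y^t=|f_t'(y)|^\delta\,P\big(\Phi_t(\cdot),f_t(y)\big)^\delta,\qquad K_t(x,y)=\frac{|f_t'(x)f_t'(y)|^\delta}{|f_t(x)-f_t(y)|^{2\delta}}.$$
Neither depends on the normalization of $f_t$, and $P^t_y$ is a $\lambda$-eigenfunction of the Laplacian $\Delta_t$ of $g_t$. Dots denote derivatives at $t=0$. Let $c_0=2\pi4^\delta$.

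\begin{lemma}\label{l.plane}
One has $\|\dot P_y\|_{L^2(\HH^3)}\lesssim\dist(y,D)^{-2}$ and
$$\int_{\HH^3}A(dP_x,dP_y)=-c_0\,\dot K(x,y).$$
\end{lemma}

\begin{proof}
Let $v=\dot f_0$. The value $(\dot P_y/P_y)(o)$ is a linear expression in $v(y)$, $v'(y)$ and $\ex v(o)$, and it vanishes on M\"obius fields. As a functional of $\mu=\bar\partial v$ it therefore has a kernel of size $O(|y-w|^{-2})$.

The visual distance from $p$ between $y$ and $w$ is $|y-w|P(p,y)^{1/2}P(p,w)^{1/2}$. By naturality,
$$|\dot P_y(p)|\lesssim P(p,y)^{\delta-1}\int_D\frac{P(p,w)}{|y-w|^2}\,d\omega_o(w)\lesssim\dist(y,D)^{-2}\,P(p,y)^{\delta-1}\,h\log\frac2h.$$
We must then integrate $h^{2\delta-3}\log^2(2/h)\,|p-y|^{4-4\delta}$ over the Euclidean ball. As $\delta>1$, the shell where $|p-y|$ is comparable to $r\leq1$ contributes $O(r^{4-2\delta}\log^2(2/r))$. This is summable over dyadic $r$ because $\delta<2$, and the first statement follows.

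Differentiating $\Delta_tP_y^t=\lambda P_y^t$ gives $(\Delta-\lambda)\dot P_y=\dive(A\,dP_y)$. We have $|A|\lesssim\sigma\leq1$, and $\sigma\lesssim h^2$ near any point of $S^2\setminus D$. It follows that $A\,dP_y\in L^2$ and $\sigma P_xP_y\in L^1$. Since $\dot P_y\in L^2$,
$$\dot P_y(p)=-\int_{\HH^3}A\big(d_q\mathcal G(p,q),dP_y(q)\big),\qquad\mathcal G(p,q)=\frac{e^{-(\delta-1)d(p,q)}}{4\pi\sinh d(p,q)}.$$

Multiply by $e^{\delta d(o,p)}$ and let $p\to x$ along the radius. Then $e^{\delta d(o,p)}\mathcal G(p,\cdot)\to P_x/2\pi$, together with its differential. Where $d(p,q)\geq1$ the differential is dominated by a multiple of $P_x(q)$, since $d(p,q)-d(o,p)$ decreases to the Busemann function. The unit ball about $p$ contributes $O(h(p)^2)$. So the right hand side tends to $-(2\pi)^{-1}\int A(dP_x,dP_y)$.

For the left hand side, normalize $f_t$ so that $v$ vanishes to third order at $x$. The hyperbolic norm of $\ex v(p)$ is then at most a constant times $\int|v|\,P(p,\cdot)^3d\omega_o=O(h(p)^2)$. Thus the motion of $p$ does not contribute to the limit. Since $e^{\delta d(o,p)}P(p,z)^\delta\to4^\delta|x-z|^{-2\delta}$, together with its derivative in $z$, the left hand side tends to $4^\delta\dot K(x,y)$.
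\end{proof}

Since $A\,du\in L^2(\HH^3)$ by Lemma \ref{l.finite}, there is a unique $\dot U\in H^1(\HH^3)$ such that
\begin{equation}\label{e.Udot}
\QQ(\dot U,\psi)=-\int_{\HH^3}A(du,d\psi)\qquad\text{for all }\psi\in H^1(\HH^3).
\end{equation}

\begin{prop}\label{p.energy}
One has
$$-c_0\,\EE_\mu'(0)=\int_{\HH^3}A(du,du),\qquad-c_0\,\EE_\mu''(0)=2\int_{\HH^3}B(du,du)-2\QQ(\dot U).$$
\end{prop}

\begin{proof}
Let $U_t=\int P_y^t\,d\nu(y)=u+\varphi_t$. For small $t$, apply Lemma \ref{l.plane} to the Beltrami differential $\bar\partial v_t$, which is supported on $f_t(D)$, and to points of $f_t(\Lambda)$. Then pull back by the volume preserving map $\Phi_t$. This bounds $\|\partial_tP_y^t\|_{L^2}$ uniformly in $t$ and $y\in\Lambda$, so $\|\varphi_t\|_{L^2}=O(t)$. It also gives
$$\int_{\HH^3}(\partial_tg_t^{-1})(dP_x^t,dP_y^t)=-c_0\,\partial_tK_t(x,y).$$
By Proposition \ref{p.metrics}(iii) and $\int\sigma U_t^2<\infty$, we may integrate against $\nu\otimes\nu$ and apply Fubini's theorem:
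\begin{equation}\label{e.first}
-c_0\,\EE_\mu'(t)=\int_{\HH^3}(\partial_tg_t^{-1})(dU_t,dU_t).
\end{equation}
At $t=0$ this is the first formula.

The function $\varphi_t\in L^2$ satisfies $(\Delta_t-\lambda)\varphi_t=\dive\big((g_t^{-1}-g^{-1})du\big)$. By dominated convergence, $t^{-1}(g_t^{-1}-g^{-1})du\to A\,du$ in $L^2$. Coercivity then gives $\varphi_t/t\to\dot U$ in $H^1$. We can now differentiate \eqref{e.first} at $0$, using $\sigma u^2$ as a dominating function:
$$-c_0\,\EE_\mu''(0)=2\int_{\HH^3}B(du,du)+2\int_{\HH^3}A(du,d\dot U).$$
By \eqref{e.Udot} the last integral is $-\QQ(\dot U)$.
\end{proof}

\section{Negative directions at a cusp}\label{s.4}

The goal of this section is the following.

\begin{prop}\label{p.negative}
Assume that $\G$ has a rank one cusp and that $\EE_\mu'(0)=0$ for every smooth $\mu$ with compact support in $\Omega$. Then $\EE_\mu''(0)<0$ for some such $\mu$.
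\end{prop}

Choose an affine coordinate in which the cusp is at $\infty$ and its stabilizer is generated by $z\mapsto z+1$. Then $\Lambda\setminus\{\infty\}$ lies in a strip $|\Im z|\leq b$. Written in the Euclidean metric, $\nu$ is a $1$-periodic Radon measure on this strip, with mass $\kappa>0$ per period. Throughout this section distances are Euclidean.

\subsection{Large scales}
For $T$ large and a function $F$ of two variables, put
$$\langle F\rangle_T=T^{2\delta-2}\iint F(x/T,y/T)\,dm=\iint\frac{F(x,y)}{|x-y|^{2\delta}}\,d\nu_T(x)\,d\nu_T(y).$$
Here $\nu_T$ is $T^{-1}$ times the image of $\nu$ under $z\mapsto z/T$. As $T\to\infty$, it converges weakly to $\kappa$ times Lebesgue measure on $\R$.

Let $\rho(x)=(1+|x|^2)^{-1}$. We say that a continuous function $F$ on $\{|\Im z|\leq1/4\}^2$ is \emph{admissible} if
$$|F(x,y)|\lesssim\min(1,|x-y|^3)\,\big(\rho(x)+\rho(y)\big).$$
Fix a smooth even function $\chi:\R\to[0,1]$ with compact support that equals $1$ near $0$. We write $\fp\int$ for Hadamard's finite part at $0$.

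\begin{lemma}\label{l.scales}
\leavevmode
\begin{enumerate}
\item If $F$ is admissible, then $\langle F\rangle_T\to\kappa^2\iint_{\R^2}F(x,y)|x-y|^{-2\delta}\,dx\,dy$.
\item There are complex numbers $Y_T$ such that, whenever $|H|+|H'|\lesssim\rho$ for a holomorphic function $H$ on the strip $|\Im z|\leq1/4$,
$$\big\langle(x-y)^2\chi(|x-y|)H(x)\big\rangle_T=Y_T\int_\R H+o(1).$$
Either $|Y_T|\to\infty$, or $\delta\neq3/2$ and $Y_T\to\kappa^2\,\fp\int_\R|s|^{2-2\delta}\chi(s)\,ds$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S=\{0\leq\Re z<1\}$. By Lemma \ref{l.finite}, $|x-y|^{2-2\delta}$ is locally integrable for $\nu\otimes\nu$. Summing over periods and using $\delta<2$, we get for $r\geq1$
$$\int_S\int_{|x-y|\leq r}|x-y|^{3-2\delta}\,d\nu(y)\,d\nu(x)\lesssim r^{4-2\delta}.$$
Hence, for $T\geq1/\eta$, the region $|x-y|\leq\eta$ contributes $O(\eta^{4-2\delta})$ to $\langle F\rangle_T$. The tails at infinity are uniformly small, because $\rho$ is integrable and $|s|^{-2\delta}$ is integrable at infinity. On the remaining compact region weak convergence applies. This proves (i).

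For (ii) define
$$Y_T=T^{2\delta-3}\int_S\int\frac{(x-y)^2}{|x-y|^{2\delta}}\,\chi\Big(\frac{|x-y|}T\Big)\,d\nu(y)\,d\nu(x).$$
The same expression with absolute values is $O(T^{2\delta-3}+\log T)$. Replace $H$ by a constant on each period of $\nu_T$, and replace the resulting Riemann sum by $\int_\R H$. The error is $O(T^{2\delta-4}+T^{-1}\log T)=o(1)$.

For large $|j|$, the integral of $(x-y)^2|x-y|^{-2\delta}$ over $S\times(S+j)$ is $\kappa^2|j|^{2-2\delta}+O(|j|^{1-2\delta})$. If $\delta<3/2$, it follows that $Y_T\to\kappa^2\int|s|^{2-2\delta}\chi$. If $\delta=3/2$, then $\Re Y_T\to\infty$. If $\delta>3/2$, the integral
$$J=\int_S\int(x-y)^2|x-y|^{-2\delta}\,d\nu(y)\,d\nu(x)$$
converges absolutely, and
$$Y_T=T^{2\delta-3}J-\kappa^2\int_\R|s|^{2-2\delta}\big(1-\chi(s)\big)\,ds+o(1).$$
This is unbounded if $J\neq0$. If $J=0$, it converges to $\kappa^2$ times the finite part.
\end{proof}

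\subsection{An identity on the line}
Let $v(z)=1/(1+z^2)$, which is real on $\R$. Write $G=G_v$ and $N=N_v$, and define
$$W(s)=-\int_\R N(x,x+s)\,dx,\qquad\mathcal H=\iint_{\R^2}\frac{G(x,y)^2}{|x-y|^{2\delta}}\,dx\,dy\in(0,\infty).$$

\begin{lemma}\label{l.line}
If $\delta\neq3/2$, then $\mathcal H=2\delta(3-2\delta)\ \fp\int_\R|s|^{-2\delta}W(s)\,ds$.
\end{lemma}

\begin{proof}
Let $\phi=v'$, let $j(\tau)=\sin\tau/\tau$ and let $w=1-j^2$. The function $[v](x,x+s)$ is the mean of $\phi$ over $[x,x+s]$. As an operator on $\phi$ it has Fourier multiplier $e^{i\tau}j(\tau)$, where $\tau=s\xi/2$. Likewise $G(x,x+s)$ has multiplier $2e^{i\tau}(\cos\tau-j(\tau))$. With the unitary Fourier transform,
$$W(s)=\int w(\tau)|\hat\phi(\xi)|^2d\xi,\qquad\int_\R G(x,x+s)^2dx=\int4\big(\cos\tau-j(\tau)\big)^2|\hat\phi(\xi)|^2d\xi.$$
Direct differentiation shows that $4(\cos\tau-j)^2=2w-\tau^2w''$. Therefore
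$$\int_\R G(x,x+s)^2\,dx=2W(s)-s^2W''(s).$$

The function $W$ is smooth and even, $W(0)=0$, and $W$ and $W'$ are bounded. Multiply by $|s|^{-2\delta}$ and integrate by parts twice over $|s|\geq\eta$. There are no boundary terms at infinity, since $\delta>1$. Those at $\pm\eta$ are a multiple of $\eta^{3-2\delta}$, which does not affect the finite part, plus $O(\eta^{5-2\delta})$. The lemma follows from $2-(2-2\delta)(1-2\delta)=2\delta(3-2\delta)$.
\end{proof}

\subsection{Proof of Proposition \ref{p.negative}}
Modify $v$ in the discs of radius $1/2$ about $\pm i$ so that it becomes a smooth vector field, and set $v_T(z)=Tv(z/T)$. For large $T$ the Beltrami differential $\bar\partial v_T$ has compact support in $\Omega$. Moreover $G_{v_T}(x,y)=G(x/T,y/T)$ and $N_{v_T}(x,y)=N(x/T,y/T)$. By \eqref{e.hess}, a complex multiple of $\bar\partial v_T$ satisfies the conclusion as soon as
\begin{equation}\label{e.goal}
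\Big|\frac\delta4\langle G^2\rangle_T+\langle N\rangle_T\Big|>\frac\delta4\big\langle|G|^2\big\rangle_T.
\end{equation}

The functions $G^2$ and $|G|^2$ are admissible and agree on $\R^2$. So $\langle G^2\rangle_T$ and $\langle|G|^2\rangle_T$ both tend to $\kappa^2\mathcal H$. By Taylor's formula,
$$N(x,y)-(x-y)^2\chi(|x-y|)H(x)$$
is admissible for $H=-\frac14(v'')^2-\frac16v'v'''$. Note that $\int_\R H=-\frac1{12}\int_\R(v'')^2\neq0$.

If $|Y_T|\to\infty$, Lemma \ref{l.scales} shows that $|\langle N\rangle_T|\to\infty$, and \eqref{e.goal} holds for large $T$. Otherwise $\delta\neq3/2$, and Lemmas \ref{l.scales} and \ref{l.line} give
$$\langle N\rangle_T\longrightarrow-\kappa^2\ \fp\int_\R|s|^{-2\delta}W(s)\,ds=-\frac{\kappa^2\mathcal H}{2\delta(3-2\delta)}.$$
The quotient of the two sides of \eqref{e.goal} then tends to
$$\Big|1-\frac2{\delta^2(3-2\delta)}\Big|.$$
For $\delta>3/2$ this exceeds $1$, because $\delta^2(3-2\delta)<0$. For $1<\delta<3/2$ it exceeds $1$, because
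$$0<\delta^2(3-2\delta)=1-(\delta-1)^2(2\delta+1)<1.$$
So \eqref{e.goal} holds for large $T$ in all cases.\qed

\section{Localized deformations and their consequences}\label{s.5}

We can now prove the theorems of the Introduction. Let $\G_n$ be as in Proposition \ref{p.covers}.

\subsection{Proof of Theorem \ref{tC}}
After rescaling $t$ we may assume $\|\mu\|_\infty\leq1$. Let $\mu_n=\sum_{\g\in\G_n}\g^*\mu$, and let $A_n$ and $B_n$ be the tensors associated to it by Proposition \ref{p.metrics}. Let $\lambda_n(t)$ be the bottom of the spectrum of the corresponding metric on $M_n$. For small $t$ one has $\lambda_n(t)=\delta_n(t)(2-\delta_n(t))$.

The volume form does not depend on $t$. The usual formulas for the perturbation of a simple eigenvalue therefore read
\begin{equation}\label{e.pert}
\|u\|^2_{M_n}\lambda_n'(0)=\int_{M_n}A_n(du,du),\qquad\|u\|_{M_n}^2\lambda_n''(0)=2\int_{M_n}B_n(du,du)-2\QQ(\dot u_n).
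\end{equation}
Here $\|u\|^2_{M_n}=[\G:\G_n]\,\|u\|_M^2$, and $\dot u_n\in H^1(M_n)$ is the solution orthogonal to $u$ of
\begin{equation}\label{e.un}
\QQ(\dot u_n,\psi)=-\int_{M_n}A_n(du,d\psi)+\lambda_n'(0)\int_{M_n}u\psi\qquad\text{for all }\psi\in H^1(M_n).
\end{equation}

By linearity $A_n=\sum_{\g\in\G_n}\g^*A$. Unfolding and Proposition \ref{p.energy} give $\|u\|_{M_n}^2\lambda_n'(0)=-c_0\EE_\mu'(0)$. Since $\lambda_n'(0)=-2(\delta-1)\delta_n'(0)$, this is the first equality of the theorem, with
$$C_\G=\frac{c_0}{2(\delta-1)\|u\|_M^2}.$$
The argument so far applies to any finite index subgroup.

We turn to the second derivative. For large $n$ the $\G_n$-translates of $D$ are disjoint. Then $\sigma_n=\sum_{\g\in\G_n}\sigma\circ\g\leq1$, and $|A_n|+|B_n|\lesssim\sigma_n$. The $\G$-translates of $D$ have finite total area, so Proposition \ref{p.covers}(i) implies $\mu_n\to\mu$ in $L^2(S^2)$. Consequently $A_n\to A$ and $B_n\to B$ pointwise and boundedly.

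Let $\mathcal F_n$ be the Dirichlet domain of $\G_n$ centered at $o$. For each $r$ it contains the ball $\mathcal B_r$ of radius $r$ about $o$ once $n$ is large. We have $\int_{\mathcal F_n}\sigma_nu^2=\int_{\HH^3}\sigma u^2$ and $\sigma_n\geq\sigma$. Hence
\begin{equation}\label{e.tail}
\int_{\mathcal F_n\setminus\mathcal B_r}\sigma_nu^2\leq\int_{\HH^3\setminus\mathcal B_r}\sigma u^2,
\end{equation}
and the right hand side tends to $0$ as $r\to\infty$, by Lemma \ref{l.finite}. It follows that
$$\int_{M_n}B_n(du,du)\longrightarrow\int_{\HH^3}B(du,du).$$
It also follows that $A_ndu$, restricted to $\mathcal F_n$ and extended by zero, converges to $A\,du$ in $L^2(\HH^3)$.

Taking $\psi=\dot u_n$ in \eqref{e.un} gives $\QQ(\dot u_n)=-\int_{M_n}A_n(du,d\dot u_n)$. By Proposition \ref{p.covers}(ii), the norms $\|\dot u_n\|_{H^1(M_n)}$ are bounded. Every subsequence thus has a further subsequence converging weakly in $H^1$ on each ball, to an element of $H^1(\HH^3)$. Since $\lambda_n'(0)\to0$, the limit solves \eqref{e.Udot}, and so it equals $\dot U$. Therefore
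$$\QQ(\dot u_n)=-\int_{\mathcal F_n}A_n(du,d\dot u_n)\longrightarrow-\int_{\HH^3}A(du,d\dot U)=\QQ(\dot U).$$

Comparing \eqref{e.pert} with Proposition \ref{p.energy}, we find $\|u\|^2_{M_n}\lambda_n''(0)\to-c_0\EE_\mu''(0)$. Finally,
$$\lambda_n''(0)=-2(\delta-1)\delta_n''(0)-2\delta_n'(0)^2,$$
and $\delta_n'(0)=O([\G:\G_n]^{-1})$. This gives the second equality.\qed

\subsection{Proof of Theorem \ref{tB}}
A rank one cusp forces $\Omega\neq\emptyset$, so $1<\delta<2$. If $\G$ is not a critical point, we take $\G'=\G$. Assume that it is critical.

The first equality of Theorem \ref{tC}, applied to $\G$ itself, shows that $\EE_\mu'(0)=0$ for every $\mu$. Every tangent vector to $\QC(\G_n)$ is represented by a smooth invariant Beltrami differential with compact support in $\G_n\backslash\Omega$. By a partition of unity, this differential has the form $\mu_n$. So each $\G_n$ is critical as well.

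Proposition \ref{p.negative} provides $\mu$ with $\EE_\mu''(0)<0$. By Theorem \ref{tC} there is $c_1>0$ such that $[\G:\G_n]\,\delta_n''(0)\leq-c_1$ for all large $n$. In particular $\G_n$ is not a local minimum.

It remains to count negative directions. For $a\in\R^{\G/\G_n}$ consider the $\G_n$-invariant differential
$$\mu_a=\sum_{\g\in\G}a_{\g\G_n}\,\g^*\mu.$$
Let $\mathbf q(a)$ be $[\G:\G_n]$ times the Hessian of $\Hff$ in the direction $\mu_a$. The deck group $\G/\G_n$ preserves the quadratic form $\mathbf q$, so all its diagonal coefficients are at most $-c_1$.

On the other hand, apply \eqref{e.pert} to $\mu_a$. We use $\QQ\geq0$, Proposition \ref{p.metrics}(ii), and the bounded multiplicity of the translates of $D$ to get
$$-\mathbf q(a)\lesssim\int_{M_n}\|\mu_a\|^2_{L^2(\omega_p)}\,u(p)^2\lesssim|a|^2\int_{\HH^3}\sigma u^2.$$
Thus the eigenvalues of $\mathbf q$ are at least $-c_2$, for some $c_2>0$ independent of $n$. Its trace is at most $-c_1[\G:\G_n]$. So it has at least $(c_1/c_2)[\G:\G_n]$ negative eigenvalues. The span of the corresponding eigenvectors injects into the tangent space of $\QC(\G_n)$, because the Hessian is negative definite on it.\qed

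\begin{proof}[Proof of Corollary \ref{cA}]
If $\Lambda$ is a round circle, every deformation of a finite index subgroup has a connected limit set, of dimension at least $1=\dim\Lambda$. Otherwise $\dim\Lambda>1$ by \cite{BJ}, and we apply Theorem \ref{tB} to a torsion-free subgroup of finite index.
\end{proof}

\subsection{Proof of Theorem \ref{tA}}\label{s.proofA}
We first lower the dimension of the gasket using Theorem \ref{tB}, and then remove the cusps by an orbifold filling.

For $7\leq k\leq\infty$ let $\mathsf W_k$ be the hyperbolic reflection group with Coxeter symbol $[3,3,k]$. It is generated by reflections $r_0,\dots,r_3$ in the faces of a polyhedron $\Pi_k\subset\HH^3$. The products $r_0r_1$, $r_1r_2$ and $r_2r_3$ have orders $3$, $3$ and $k$, and the other pairs commute. The mirrors of $r_1,r_2,r_3$ have a common perpendicular plane.

For $k<\infty$, truncating $\Pi_k$ along this plane leaves a compact polyhedron. So the torsion-free finite index subgroups of $\mathsf W_k$ have compact convex cores with totally geodesic boundary, and the underlying manifolds are acylindrical. For $k=\infty$ the four mirrors can be taken to be bounded by
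$$\Im z=0,\qquad|z-i/2|=1,\qquad\Re z=1/2,\qquad\Re z=0.$$
The group $\mathsf W_\infty$ is geometrically finite with a rank one cusp at $\infty$. Its limit set is the Apollonian gasket contained in the strip $|\Im z|\leq1/2$. We position the polyhedra so that $\Pi_k\to\Pi_\infty$ and the generators converge.

Apply Theorem \ref{tB} to a torsion-free, orientation preserving subgroup of finite index in $\mathsf W_\infty$. We obtain a finite index subgroup $\G'<\mathsf W_\infty$, a $\G'$-invariant Beltrami differential $\mu'$ with $\|\mu'\|_\infty\leq1$, and $0<t\leq t_0$, such that the deformation of $\G'$ by $t\mu'$ has dimension $\delta'$ with
$$1<\delta'<\delta_{\mathcal A}.$$

Let $k$ run over the multiples of the order of $r_2r_3$ modulo the normal core of $\G'$. The kernel of $\mathsf W_\infty\to\mathsf W_k$ is then contained in $\G'$, so the image $\G'_k$ of $\G'$ has the same finite index. The orbifolds $O_k=\G'_k\backslash\HH^3$ and $O_\infty=\G'\backslash\HH^3$ consist of the same number of copies of $\Pi_k$ and $\Pi_\infty$ respectively, glued in the same pattern.

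The union of the corresponding triangles at infinity is a fundamental domain for $\G_k'$ on its domain of discontinuity. Let $\mu'_k$ be the $\G'_k$-invariant differential that agrees with $\mu'$ on it. Each translate of the triangle $\overline{\Pi}_k\cap S^2$ converges to the corresponding translate of $\overline{\Pi}_\infty\cap S^2$, and the latter cover almost all of the sphere. Hence $\mu_k'\to\mu'$ in measure.

Equip $O_k$ with the metric $g_t$ associated to $\mu_k'$, and $O_\infty$ with the one associated to $\mu'$. These hyperbolic metrics are uniformly bi-Lipschitz to the undeformed ones, and they converge on compact sets. Let $\lambda_0(O_k)$ denote the bottom of the spectrum. We claim that
\begin{equation}\label{e.semi}
\liminf_{k\to\infty}\lambda_0(O_k)\geq\lambda_0(O_\infty)=\delta'(2-\delta').
\end{equation}
This is an instance of continuity under strong convergence, as in McMullen \cite{McM99}. We give a direct proof.

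For $i=1,2,3$ let $d_i$ be the undeformed distance on $\Pi_k$ to the mirror of $r_i$, viewed as a function on $O_k$. Fix a large $r$. Even for $k=\infty$, these three mirrors have no common point in $\HH^3$ or at infinity. So the set $\{\max_id_i\leq2r\}$ has diameter bounded independently of $k$, and stays at bounded distance from a base point.

Choose functions $\chi_0,\dots,\chi_3$ on $O_k$ with $\sum\chi_i^2=1$ and $|d\chi_i|\lesssim1/r$, such that $\chi_0$ is supported in $\{\max_id_i\leq2r\}$ and $\chi_i$ is supported in $\{d_i\geq r\}$ for $i\geq1$. For every smooth compactly supported $\varphi$ on $O_k$,
$$\int|d\varphi|^2\geq\sum_{i=0}^3\int|d(\chi_i\varphi)|^2-\frac C{r^2}\int\varphi^2,$$
where $C$ is independent of $k$ and $r$.

For $k<\infty$ and $i\geq1$, the three reflections other than $r_i$ generate a finite group. Each component of the preimage of $\{d_i>0\}$ in $\HH^3$ therefore has finite stabilizer. Lifting to $\HH^3$ shows that $\int|d(\chi_i\varphi)|^2\geq\int(\chi_i\varphi)^2$.

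The function $\chi_0\varphi$ is supported in a region that is $(1+o(1))$-bi-Lipschitz to a region of $O_\infty$ as $k\to\infty$. So $\int|d(\chi_0\varphi)|^2\geq(\lambda_0(O_\infty)-o(1))\int(\chi_0\varphi)^2$. Since $\lambda_0(O_\infty)<1$, letting $k\to\infty$ and then $r\to\infty$ proves \eqref{e.semi}.

Fix $k$ so large that $\lambda_0(O_k)>\delta_{\mathcal A}(2-\delta_{\mathcal A})$, and let $\widehat O$ be a finite manifold cover of $O_k$. It has the same bottom of the spectrum as $O_k$. It is a quasiconformal deformation of a convex cocompact manifold with totally geodesic convex core boundary, so it is convex cocompact and acylindrical. By Theorem \ref{t.spec}, its limit set has dimension strictly smaller than $\delta_{\mathcal A}$.\qed

\end{document}
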